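# Quantum bow varieties and the Mirković–Vybornov isomorphism for all coweights

Claude

*Autonomous unpublished manuscript*

**Abstract.** We quantize Cherkis bow varieties by quantum Hamiltonian reduction. For a balanced bow diagram we prove that the result is the quantized Coulomb branch of the corresponding quiver gauge theory of affine type A, as conjectured by Nakajima and Takayama. We also prove that the reduction is unchanged by Hanany–Witten transitions. It follows that every truncated shifted Yangian of $\mathfrak{sl}_n$ is a parabolic W-algebra attached to a composition. This removes the dominance hypothesis from the quantum Mirković–Vybornov isomorphism of Webster, Weekes and Yacobi.

## 1. Introduction

The Mirković–Vybornov isomorphism [MV] identifies a slice between two Schubert varieties in the affine Grassmannian of $PGL_n$ with the intersection of a Slodowy slice and a nilpotent orbit closure in $\mathfrak{gl}_N$. Webster, Weekes and Yacobi [WWY], extending work of Brundan and Kleshchev [BK], lifted it to quantizations. They showed that for *dominant* coweights $\lambda\ge\mu$, the truncated shifted Yangian $Y^\lambda_\mu$ is a parabolic W-algebra.

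The algebra $Y^\lambda_\mu$ is defined whether or not $\mu$ is dominant. It is the quantized Coulomb branch of a quiver gauge theory [BFN2, W], and such theories exist for the affine quiver too. Nakajima and Takayama [NT] proved that every Coulomb branch of affine type A is a bow variety, that is, a Hamiltonian reduction of a certain finite-dimensional symplectic manifold. In their introduction they conjectured that the corresponding quantum Hamiltonian reduction is the quantized Coulomb branch. Our main result is this conjecture.

**Theorem A** (Theorem 4.1(a)). *For the cyclic quiver with $n\geq1$ vertices and arbitrary dimension and framing vectors, the quantized Coulomb branch is isomorphic to the quantum Hamiltonian reduction attached to the balanced bow diagram. The isomorphism is graded and is defined over the polynomial ring in $\hbar$ and the flavour parameters.*

The classical bow variety can be presented by many diagrams. The same is true of its quantization.

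**Theorem B** (Theorem 4.1(b)). *The quantum Hamiltonian reduction attached to any bow diagram is unchanged by Hanany–Witten transitions.*

In finite type these two theorems give a quantum Mirković–Vybornov isomorphism with no condition on $\mu$. Let $\pi=(p_1,\dots,p_n)$ be a composition of $N$ with positive parts, in any order. Put
$$\mathfrak m_\chi=\operatorname{span}\{e_{lk}-\delta_{l,k+1}\ :\ k<l,\ \ l\ne p_1+\dots+p_i+1\text{ for all }i\}\subset U(\mathfrak{gl}_N).\tag{1.1}$$
Let $W(\pi,\mathfrak p)$ be the reduction by $\mathfrak m_\chi$ of the twisted differential operators on $GL_N/P$.

**Theorem C** (Theorem 4.1(c)). *Let $\lambda$ be a dominant coweight of $\mathfrak{sl}_n$ and let $\mu\le\lambda$ be arbitrary. For all values of the parameters there is a filtered isomorphism $Y^\lambda_\mu\cong W(\pi,\mathfrak p)$, with $\pi$ and $\mathfrak p$ as in Section 1.2. It identifies the Gelfand–Tsetlin subalgebras.*

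For example, $\pi=(2,1)$ realizes the $\mathfrak{sl}_2$ algebra $Y^{3\varpi}_{-\varpi}$ as the reduction of $U(\mathfrak{gl}_3)$ by the single element $e_{21}-1$.

**Corollary** (Corollaries 4.2 and 4.3). *$W(\pi,\mathfrak p)$ is free over its Gelfand–Tsetlin subalgebra. In affine type, quantized Coulomb branches with dominant $\mu$ and nonzero framing are quantized Nakajima quiver varieties.*

**Remark 1.1.**

1. The conjecture in [NT] refers to the construction of Finkelberg and Rybnikov [FR] and does not write out the reduction. We quantize the presentation of the triangle part in [NT, Remark 3.4]. This gives relations (3.1) of the kind used in [FR], together with an invertible determinant that encodes the stability conditions.
2. Finkelberg and Rybnikov treated the unframed reduction without stability conditions, and showed that it is generically a quotient of a Borel affine Yangian. The classical form of Theorem B is [NT, Proposition 7.1], and the classical form of Theorem C is due to Ji [J]. Kodera and Nakajima [KN] identified the Jordan quiver algebras with spherical Cherednik algebras. Losev [L] compared parabolic W-algebras with quantized quiver varieties of finite type A. Kamnitzer, Pham and Weekes [KPW] studied reductions between neighbouring algebras $Y^\lambda_\mu$.
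3. For dominant $\mu$, the subalgebra (1.1) is generally not the one used in [WWY]. Comparing Theorem C with their theorem shows that the two reductions agree.

Outside the dominant case the gradings need not be bounded below, so an isomorphism cannot be detected on classical limits alone. We first show that the module defining the reduction is free over the Gelfand–Tsetlin subalgebra $\Gamma$. We then embed the reduction in a ring of difference operators and compare it with the Coulomb branch at the height one primes of $\Gamma$. This follows the codimension two method used classically in [BFN1, NT]. Theorem B comes from a partial Fourier transform.

### 1.1. Notation

We work over $\mathbb C$, and a bar denotes reduction modulo $\hbar$. In the algebra $D_\hbar(X)$ of differential operators, a coordinate and its momentum satisfy $[x,\partial_x]=\hbar$. If $g$ is a matrix of coordinates, $\partial_g$ is the matrix with $[g_{pq},(\partial_g)_{qp}]=\hbar$. In a product of matrices, entries are multiplied in the order written. The algebra $U_\hbar(\mathfrak{gl}_N)$ has relations $[e_{pq},e_{rs}]=\hbar(\delta_{qr}e_{ps}-\delta_{ps}e_{rq})$.

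If $H$ acts on an algebra $\mathcal R$ and $\mathfrak h_\chi$ is the image of a shifted quantum comoment map, we write $\mathcal R/\!/H=(\mathcal R/\mathcal R\mathfrak h_\chi)^H$.

### 1.2. Combinatorial data

A **bow diagram** is an oriented circle with finitely many points marked $\times$ or $\circ$, and a space $V_\sigma=\mathbb C^{v_\sigma}$ on each segment $\sigma$ between them. We write $V_-,V_+$ for the spaces before and after a point, and $v_\pm$ for their dimensions. Each $\times$ carries a variable $t$ and each $\circ$ a variable $z$. Let $\Bbbk$ be the polynomial ring in these variables and $\hbar$.

A **Hanany–Witten transition** is the replacement
$$k\ \circ_{z}\ m\ \times_t\ m'\quad\longleftrightarrow\quad k\ \times_t\ m''\ \circ_{z-t}\ m',\qquad m+m''=k+m'+1,\tag{1.2}$$
where the integers are the dimensions, all nonnegative.

A diagram with $n\ge1$ points $\times$ is **balanced** if $v_-=v_+$ at every $\circ$. The points $\times$ then cut the circle into arcs $i\in\mathbb Z/n$. Arc $i$ has a single dimension $v_i$, contains $\ell_i$ points $\circ$ with variables $z_{i,k}$, and ends at a point $\times$ with variable $t_i$.

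Given $\lambda\ge\mu$ for $\mathfrak{sl}_n$, write $\lambda=\sum\ell_i\varpi_{n-i}$ and $\lambda-\mu=\sum v_i\alpha_{n-i}$, as in [WWY]. Put $v_0=v_n=0$, and choose $\ell_0\ge0$ so large that
$$p_i=v_i-v_{i-1}+\ell_0+\dots+\ell_{i-1}\ge1\qquad(1\le i\le n).$$
This defines a balanced diagram and a composition $\pi$ of $N=\sum_{i=0}^{n-1}(n-i)\ell_i$. Let $\mathfrak p\subset\mathfrak{gl}_N$ be a parabolic subalgebra with $\ell_i$ blocks of size $n-i$, in decreasing order of size. The parts of $\pi$ are weakly increasing exactly when $\mu$ is dominant.

## 2. The Coulomb branch side

Fix a balanced diagram. Let $\mathcal A$ be the quantized Coulomb branch [BFN1] of
$$\mathbf G=\prod_i GL(v_i),\qquad \mathbf N=\bigoplus_i\operatorname{Hom}(\mathbb C^{v_i},\mathbb C^{v_{i+1}})\oplus\bigoplus_i\operatorname{Hom}(\mathbb C^{\ell_i},\mathbb C^{v_i}).$$
The **weights** of $\mathbf N$, including flavour, are the forms $\xi=w_{i+1,s}-w_{i,r}+t_i$ and $\xi=w_{i,r}-z_{i,k}$. We have absorbed a half-integer shift: the flavour parameters of [BFN2] are our $t_i-\hbar/2$ and $z_{i,k}+\hbar/2$.

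### 2.1. Difference operators

Put $\mathcal P=\Bbbk[w_{i,r}]$, $\Sigma=\prod S_{v_i}$ and $\Gamma=\mathcal P^\Sigma$. Let $L$ and $K$ be the fraction fields of $\mathcal P$ and $\Gamma$. Let $\Lambda$ be the coweight lattice, with basis $\varepsilon_{i,r}$, and put $\mathbf 1=\sum\varepsilon_{i,r}$. Define
$$\mathcal D=\bigoplus_{\nu\in\Lambda}Lu^\nu,\qquad u^\nu f(w)=f(w+\hbar\nu)u^\nu .$$
The **support** of an element is the set of $\nu$ that occur in it. Let $\mathcal P^\circ$ be obtained from $\mathcal P$ by inverting $\alpha+j\hbar$ for all roots $\alpha$ of $\mathbf G$ and all $j\in\mathbb Z$. Put
$$r_\nu=\prod_\xi\prod_{j=1}^{-\xi(\nu)}(\xi-j\hbar)\,u^\nu,\qquad \epsilon_\nu=\prod_\alpha\prod_{j=0}^{\alpha(\nu)-1}(\alpha+j\hbar).$$

**Theorem 2.1** ([BFN1, §§5–6], [BFN2, Appendix A], [W]).

(a) *$\mathcal A$ is a subalgebra of $\mathcal D^\Sigma\cap\bigoplus\mathcal P^\circ r_\nu$ containing $\Gamma$. It is contained in the corresponding algebra $\mathcal A^{\rm pure}$ for $\mathbf N=0$.*

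(b) *$\mathcal A$ is filtered by $\Gamma$-bimodules $\mathcal A_{\le\nu}$, for $\nu$ dominant, supported on the orbits of the dominant $\nu'\le\nu$. Taking the term in $u^\nu$ identifies $\mathcal A_{\le\nu}/\mathcal A_{<\nu}$ with $\mathcal P^{\Sigma_\nu}\epsilon_\nu^{-1}r_\nu$.*

(c) *$\mathcal A$ is generated by the operators $M_\nu(f)=\sum_{\sigma\in\Sigma/\Sigma_\nu}\sigma(f\epsilon_\nu^{-1}r_\nu)$, for $\nu$ minuscule and $f\in\mathcal P^{\Sigma_\nu}$. The same holds for $\mathcal A^{\rm pure}$.*

(d) *For the diagram of $\lambda\ge\mu$, specializing all $t_i$ to $\hbar/2$ turns $\mathcal A$ into $\mathbf Y^\lambda_\mu\otimes\mathbb C[z_{0,1},\dots,z_{0,\ell_0}]$. Here $\mathbf Y^\lambda_\mu$ is the Rees algebra of the truncated shifted Yangian, with formal roots as parameters.*

By (a) and (b), $\mathcal A$ is free as a left or right $\Gamma$-module, and $\mathcal A\otimes_\Gamma\mathcal P^\circ=\bigoplus\mathcal P^\circ r_\nu$. We grade $\mathcal A$ by giving the variables of $\mathcal P$ degree $1$ and $u^{\varepsilon_{i,r}}$ any degree depending only on $i$. These gradings differ from half the homological grading by linear functions on $\pi_1(\mathbf G)$.

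Put $E_{i,r}=\epsilon_{\varepsilon_{i,r}}^{-1}r_{\varepsilon_{i,r}}$ and $E_i^k=\sum_rw_{i,r}^kE_{i,r}\in\mathcal A$. Define
$$\zeta_{ij}(d)=(d+\hbar)^{\delta_{ij}}(t_i-d)^{\delta_{j,i+1}}(d+t_j-\hbar)^{\delta_{i,j+1}}.$$
For $(i,r)\neq(j,s)$ and $d=w_{i,r}-w_{j,s}$, direct multiplication gives
$$\zeta_{ij}(d)\,E_{i,r}E_{j,s}=(-1)^{\delta_{ij}}\zeta_{ji}(-d)\,E_{j,s}E_{i,r}.\tag{2.1}$$

### 2.2. Generators in codimension one

Let $\mathcal A^+\subset\mathcal A$ be generated by $\Gamma$ and the $E_i^k$. Let $\mathcal A'$ be generated by $\mathcal A^+$ and $r_{-\mathbf 1}$. Let $S$ be the set of $\Sigma$-invariant products of forms $\xi+j\hbar$, where $j\in\mathbb Z$ and $\xi$ is a weight not lying in $\Bbbk$.

**Lemma 2.2.** (a) *$u^{\mathbf 1}s\in\mathcal A^+$ for some $s\in S$.*

(b) *For $x\in\mathcal A$, the ideal $J_x=\{\gamma\in\Gamma:x\gamma\in\mathcal A'\}$ lies in no height one prime.*

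*Proof.* **Inverting $S$.** Let $x\in\mathcal D^\Sigma$ and $s\in S$. Then $x$ is killed by the product, over its support, of the operators $y\mapsto sy-y\,s(w-\hbar\nu)$. Expanding this product gives $s^{-1}x\in\Gamma x\Gamma S^{-1}$. Hence $\mathcal A^+S^{-1}$ and $\mathcal A'S^{-1}$ are algebras.

Fix $i$. Write $M_k(f)\in\mathcal A^{\rm pure}$ for the operator of coweight $\varepsilon_{i,1}+\dots+\varepsilon_{i,k}$, where $f$ is a symmetric polynomial in $w_{i,1},\dots,w_{i,k}$. The coefficient of $r_{\varepsilon_{i,1}}$ divides an element of $S$, so all $M_1(f)$ lie in $\mathcal A^+S^{-1}$. Given a symmetric $f$ in $k+1$ variables, write
$$f(x_1,\dots,x_k,y)\,y^k\prod_{q=1}^k(y-x_q-\hbar)=\sum_af_a(x)g_a(y)$$
with $f_a$ symmetric. Then $\sum_aM_k(f_a)M_1(g_a)=(-1)^kM_{k+1}(f)$. Indeed, the terms that shift one variable twice vanish. The others are summed by the identity $\sum_{r\in I}w_r^k/\prod_{s\in I\setminus r}(w_r-w_s)=1$ for $|I|=k+1$.

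So every $M_k(f)$ lies in $\mathcal A^+S^{-1}$. Taking $k=v_i$ for all $i$ proves (a). Since $u^{-\mathbf 1}\in\mathcal A'S^{-1}$, Theorem 2.1(a),(c) give $\mathcal A\subset\mathcal A^{\rm pure}\subset\mathcal A'S^{-1}$. Thus $J_x$ meets $S$.

**Inverting the roots.** Put $\tilde{\mathcal P}=\mathcal P^\circ[\hbar^{-1}]$. At any point of $\operatorname{Spec}\tilde{\mathcal P}$, the points $w-\hbar\nu$ lie in distinct $\Sigma$-orbits. By the Chinese remainder theorem, the $\Gamma$-$\tilde{\mathcal P}$-bimodule $\mathcal A'\tilde{\mathcal P}$ is therefore $\Lambda$-graded. In particular it is an algebra.

Call $\nu$ *good* if the ideal $\{f\in\tilde{\mathcal P}:r_\nu f\in\mathcal A'\tilde{\mathcal P}\}$ lies in no height one prime. The $\varepsilon_{i,r}$ and $-\mathbf 1$ are good. We have
$$r_\nu r_{\nu'}=g\,r_{\nu+\nu'},\qquad r_{\nu'}r_\nu=g'r_{\nu+\nu'}$$
with $g,g'\in\mathcal P$ coprime. To see this, note that a weight $\xi$ contributes only if $\xi(\nu)\xi(\nu')<0$. It then contributes factors $\xi+j\hbar$ with $j\ge0$ to one of $g,g'$, and with $j<0$ to the other.

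Hence sums of good coweights are good, and so every coweight is good. Now use $\mathcal A\subset\bigoplus r_\nu\mathcal P^\circ$ and take $\Sigma$-invariants. It follows that $J_x$ lies in no height one prime of $\Gamma$ that survives in $\tilde{\mathcal P}^\Sigma$. All height one primes meeting $S$ survive, and (b) follows. ∎

## 3. Around quantum bows

### 3.1. The reduction

To each marked point we attach a variety $X_j$, a unipotent group $U_j$ acting on it, and matrices $B_\pm$ of differential operators. These matrices are comoment maps for $GL(V_\pm)$.

**A point $\circ$.** Let $X_j=\operatorname{Hom}(V_-,V_+)$, with coordinate matrix $C$ and $D=\partial_C$. Let $U_j=1$, and put $B_+=CD+z$ and $B_-=DC+z$.

**A point $\times$ with $m=v_-\le m'=v_+$.** Let $X_j$ consist of the matrices $g$ of size $m'\times\max(m',m+1)$ whose first $m'$ columns have nonzero determinant $\Delta$. Put $e=\partial_gg$. Let $U_j$ be the group of upper unitriangular matrices whose first $m+1$ columns are standard, acting on the right. Its shifted comoment map spans
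$$\mathfrak u_\chi=\operatorname{span}\{e_{lk}-\delta_{l,k+1}:l\ge m+2,\ k<l\}.$$
Define the following matrices:

- $A$ consists of the first $m$ columns of $g$, and $a$ is the next column;
- $B_-$ is the upper left $m\times m$ block of $e$, and $b=(e_{m+1,r})_{r\le m}$;
- $B_+=g\partial_g-t$.

Their entries define elements of $D_\hbar(X_j)[t]/\!/U_j$. From $(g\partial_g)g=ge$ and the canonical commutation relations we get
$$(B_++t)A-AB_-=ab,\qquad[a_s,b_r]=\hbar A_{sr}.\tag{3.1}$$
The entries of $a$ commute with each other and with $A,B_-$. The entries of $b$ commute with each other and with $A,B_+$. The element $\Delta$ commutes with $A,a,b$.

**A point $\times$ with $v_->v_+$.** Apply the preceding construction to the reversed point, with variable $\tilde t=\hbar-t$, and mark the result by tildes. Put
$$A=\tilde A^T,\quad a=\tilde b^T,\quad b=-\tilde a^T,\quad B_+=\tilde B_-^T+v_+\hbar,\quad B_-=\tilde B_+^T-v_-\hbar.\tag{3.2}$$
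Transposing (3.1) shows that it holds again.

If $v_-=v_+$, the two constructions are isomorphic. Substitute $a=A\alpha$ and apply the Fourier transform in $\alpha$. This matches $A,a,b$, and by (3.1) it matches $B_\pm$ up to a common scalar. Conjugation by a formal power of $\Delta$ removes that scalar.

**Definition.** Put $X=\prod X_j$, $U=\prod U_j$, $G=\prod_\sigma GL(V_\sigma)$ and $H=G\ltimes U$. Each segment $\sigma$ has a matrix $B_+^\sigma$ from the point before it and a matrix $B_-^\sigma$ from the point after it. Let $\mathfrak h_\chi$ be spanned by the $\mathfrak u_\chi$ and the entries of all $B^\sigma_+-B^\sigma_--v_\sigma\hbar$. Writing $D_\Bbbk$ for $D_\hbar(X)$ with scalars extended to $\Bbbk$, set
$$Q=D_\Bbbk/D_\Bbbk\mathfrak h_\chi,\qquad\mathcal B=Q^H.$$

We grade $\mathcal B$ as follows. The variables of $\Bbbk$ have degree $1$, as does the product of a coordinate and its momentum. The matrices $C$ and $A$ have degree $0$. At each $\times$ choose any integer $d$, and give column $k>m$ of $g$ degree $d+k-m-1$. In (3.2) use $\tilde d=1-d$.

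The following form of Skryabin's theorem lets us manipulate these reductions.

**Lemma 3.1.** *Let $\mathcal N$ be a module over the algebra $U_\hbar(\mathfrak{gl}_{m'})$ generated by $e$, with a compatible rational action of $U_j$ for which $\mathfrak u_\chi$ acts as $\hbar$ times the differential. Then $H^{>0}(U_j,\mathcal N)=0$.*

*Proof.* The group $U_j$ is the one attached to an even good grading for a nilpotent of hook type. The module $\mathcal N_0=U_\hbar/U_\hbar\mathfrak u_\chi$ is nonnegatively graded. Modulo $\hbar$ it is $\mathbb C[U_j]$ tensored with a trivial module, so it is acyclic, as in [GG, §5]. Every $\mathcal N$ is a quotient of a direct sum of modules induced from finite-dimensional $U_j$-modules, and these are iterated extensions of $\mathcal N_0$. Since $U_j$ has finite cohomological dimension, descending induction on the degree finishes the proof. ∎

Since $G$ is reductive, taking $H$-invariants is exact on such modules. So $\mathcal B$ may be computed in stages, and it commutes with every base change of $\Bbbk$. In particular $\bar{\mathcal B}=\bar Q^H$.

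### 3.2. The Gelfand–Tsetlin subalgebra

The entries of a matrix $B_\pm$ of size $v$ satisfy the relations of $U_{\mp\hbar}(\mathfrak{gl}_v)$. The Harish-Chandra isomorphism identifies the centre with the symmetric polynomials in $w_1,\dots,w_v$. We fix the origin by
$$\sum w_r=\operatorname{tr}B_+-\tbinom v2\hbar,\qquad\text{respectively}\qquad\sum w_r=\operatorname{tr}B_-+\tbinom{v+1}2\hbar.$$
With this choice, the two ends of a segment define the same elements of $\mathcal B$.

At a point $\circ$ with $v_-=v_++k$ and $k\ge0$, the Capelli identities give
$$\{w^-\}=\{w^+\}\cup\{z+\hbar,\dots,z+k\hbar\},\qquad\det C\det D=\prod_r(w_r-z)\ \text{ if }k=0.\tag{3.3}$$
Indeed, on polynomials of isotypic type $\kappa$, both $w_r^+$ and $w_r^-$ act by $z-\hbar(\kappa_r+v_+-r)$.

For the rest of Sections 3.2 and 3.3 the diagram is balanced. By (3.3) we obtain a homomorphism $\Gamma\to\mathcal B$, and so a right action of $\Gamma$ on $Q$.

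**Proposition 3.2.** *$Q$ is a free right $\Gamma$-module with a basis containing $1$.*

*Proof.* Filter by order of differential operators, with $\Bbbk$ in order $0$. Consider the symbols of a basis of $\mathfrak h_\chi$ and of the $\sum v_i$ generators of $\Gamma$ over $\Bbbk$. Their zero set $\mathcal Z_0\subset T^*X$ is the part of the zero level of the moment map on which all $B^\sigma$ are nilpotent. Counting gives $\dim X=\dim H+\sum v_i$. So these symbols form a regular sequence provided that $\dim\mathcal Z_0\le\dim X$.

The quasi-affine variety $X_j/U_j$ is multiplicity free for $GL(V_-)\times GL(V_+)$. This follows from the Peter–Weyl theorem, $(GL,GL)$-duality, and branching from $GL_{m+1}$ to $GL_m$. Hence a Borel subgroup has finitely many orbits on it [Br]. In the zero level of $U_j$ in $T^*X_j$, the locus where $B_-$ and $B_+$ are strictly triangular is thus a finite union of conormal bundles. It has dimension $\dim X_j$.

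A nilpotent orbit $\mathbb O$ meets the strictly triangular matrices in dimension $\frac12\dim\mathbb O$ [Sp]. So the fibre of $(B_-,B_+)$ over a point of $\mathbb O_-\times\mathbb O_+$ has dimension at most
$$\dim X_j-\tfrac12(\dim\mathbb O_-+\dim\mathbb O_+).$$
Sum over $j$ and add $\sum_\sigma\dim\mathbb O_\sigma$. Each segment has two ends, so $\dim\mathcal Z_0\le\dim X$.

The filtration is bounded below, so the Koszul complex shows that $\operatorname{gr}Q$ is the quotient of $\mathbb C[T^*X]\otimes\Bbbk$ by the symbols of $\mathfrak h_\chi$. The remaining symbols form a regular sequence on this nonnegatively graded module. It is therefore free over $\operatorname{gr}\Gamma$, with $1$ in a basis, and we lift that basis to $Q$. ∎

For the unframed case, a dimension estimate of this kind is in [FR]. The use of Borel orbits is in the spirit of [FGT].

Put $c_i=\frac12\sum_rw_{i,r}(w_{i,r}-\hbar)$. Up to a scalar this is $\frac12\operatorname{tr}(B_\pm^2\mp v_i\hbar B_\pm)$, computed at any segment of arc $i$. If $a$ and $b$ are a column and a row with
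$$[a_p,(B_+)_{rs}]=\hbar\delta_{ps}a_r,\qquad[b_p,(B_-)_{rs}]=\hbar\delta_{pr}b_s,\tag{3.4}$$
then $[a,c_i]=\hbar B_+a$ and $[b,c_i]=\hbar\,bB_-$. The columns $B_+^ka$ and rows $bB_-^k$ again satisfy (3.4).

Now take $a,B_+$ from the point $\times$ at the start of arc $i$, and $b,B_-$ from the one at its end. Let $\mathbf C_i$ be the composite of the matrices $C$ along the arc. The algebra $\bar{\mathcal B}$ is commutative, so $\theta_i=\hbar^{-1}[\,\cdot\,,c_i]$ acts on $\mathcal B$, and
$$\theta_i^{k+l}(b\,\mathbf C_i\,a)=(bB_-^k)\,\mathbf C_i\,(B_+^la).\tag{3.5}$$

For $n\ge2$ put $\mathsf E_i^k=\theta_i^k(b\,\mathbf C_ia)$. For $\ell_i=0$ these are the generators used in [FR]. For $n=1$ put $\mathsf E^k=\theta^k\operatorname{tr}(\mathbf CA)$. In that case, computing $\theta$ at both ends gives $\operatorname{tr}(\mathbf CB_+A)=\operatorname{tr}(\mathbf CAB_-)$. Then (3.1) gives $b\,\mathbf Ca=(t-\hbar)\mathsf E^0$.

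Finally, define two elements of $\mathcal B$:
$$\mathbf\Delta=\prod_\times\Delta\prod_\circ\det C,\qquad\mathbf\Delta'=\prod_\times\Delta^{-1}\prod_\circ\det D.$$
The element $\mathbf\Delta$ commutes with every $\mathsf E_i^0$, and $\mathbf{\Delta\Delta}'=\prod(w_{i,r}-z_{i,k})$ by (3.3).

### 3.3. The classical limit

Set $\hbar=0$. At a point $\times$ with $m<m'$, the equations $\mathfrak u_\chi=0$ imply that
$$(A,a,B_+a,\dots,B_+^{m'-m-1}a)=gu$$
for a unique $u\in U_j$. The reduction by $U_j$ is therefore the scheme of data $(B_\pm,A,a,b)$ with $(B_++t)A-AB_-=ab$ and with this matrix invertible. For $m=m'$ the condition is that $A$ is invertible, and for $m>m'$ it is the transposed condition. These are the triangle parts of [NT], so $\operatorname{Spec}\bar{\mathcal B}$ is the deformed bow variety.

**Proposition 3.3.** *There is an injective homomorphism of $\bar\Gamma$-algebras $\psi:\bar{\mathcal B}\to\bar{\mathcal A}$ with $\psi(\bar{\mathsf E}_i^k)=\bar E_i^k$ and $\psi(\bar{\mathbf\Delta})=\pm u^{\mathbf 1}$. It becomes an isomorphism after tensoring with $\bar L=\operatorname{Frac}\bar{\mathcal P}$.*

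*Proof.* **Inverting the roots.** After base change to $\bar{\mathcal P}^\circ$ we may diagonalize all the $B^\sigma$, which reduces $G$ to its maximal torus $T$. Then $C$ and $D$ are diagonal, and the equations are
$$C_rD_r=w_{i,r}-z,\qquad\xi_{sr}A_{sr}=a_sb_r,\qquad\text{where }\xi_{sr}=w_{i+1,s}-w_{i,r}+t_i.$$
Over $\bar L$, the Cauchy–Vandermonde determinant gives
$$\Delta=\pm\,\mathrm V_i\mathrm V_{i+1}\prod a_s\prod b_r\Big/\prod\xi_{sr},$$
where $\mathrm V_i$ is the Vandermonde determinant in the $w_{i,r}$. So over $\bar L$ the solutions form a torus with coordinates $a_s,b_r,C_r$. Its $T$-invariants are the Laurent polynomials in the products $b_rC_r\cdots C_ra_r$, one for each pair $(i,r)$.

Define $\psi$ by the substitution
$$a_s\mapsto1,\qquad C_r\mapsto1,\qquad b_r\mapsto\frac{\prod_s\xi_{sr}}{\prod_{r'\ne r}(w_{i,r}-w_{i,r'})}\,u^{\varepsilon_{i,r}}.$$
This gives a $\Sigma$-equivariant isomorphism $\bar{\mathcal B}\otimes\bar L\cong\bigoplus\bar Lu^\nu$ with the stated values. It is injective on $\bar{\mathcal B}$, which is torsion free by Proposition 3.2.

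The ring $\bar{\mathcal B}\otimes\bar{\mathcal P}^\circ$ is spanned by $T$-invariant monomials in $A_{sr},a_s,b_r,\Delta^{-1},C_r,D_r$. Such a monomial maps to $fu^\nu$ for some $f\in\bar{\mathcal P}^\circ$. The order of $f$ along $\xi_{sr}$ is the number of factors $b_r$ and $A_{s'r}$ with $s'\ne s$. The integer $-\xi_{sr}(\nu)$ is this same number minus the number of factors $a_s$ and $A_{sr'}$ with $r'\ne r$.

Likewise, the order of $f$ along $w_{i,r}-z$ is the number of factors $D_r$, which is at least $-\nu_{i,r}$. Hence $fu^\nu\in\bar{\mathcal P}^\circ\bar r_\nu$. So $\psi(\bar{\mathcal B})\subset\bar{\mathcal A}[\delta_1^{-1}]$, where $\delta_1$ is the product of the roots.

**Inverting the weights.** Let $\delta_2$ be the product of all weights $\xi$, and work where $\delta_2\ne0$. Every $C$ is then invertible.

Every $a$ is also cyclic for $B_+$. Otherwise a left eigenvector $\varphi$ of $B_+$ would kill $a$. Since $B_++t$ and $B_-$ have disjoint spectra, (3.1) would then give $\varphi A=0$. This contradicts $\Delta\neq0$.

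So the vectors $B^kC\cdots Ca$ give a basis of every $V_\sigma$. In these bases $B$ is a companion matrix, $C=1$, $D=B-z$, and $a$ is the first basis vector. The entries of $b$ are the $\bar{\mathsf E}_i^k$, multiplied by $t$ if $n=1$. Finally, $A$ is the unique solution of its linear equation.

Thus $\bar{\mathcal B}[\delta_2^{-1}]$ is generated over $\bar\Gamma[\delta_2^{-1}]$ by the $\bar{\mathsf E}_i^k$ and $\bar{\mathbf\Delta}^{-1}$. Hence $\psi(\bar{\mathcal B})\subset\bar{\mathcal A}[\delta_2^{-1}]$. Since $\delta_1,\delta_2$ are coprime and $\bar{\mathcal A}$ is free over $\bar\Gamma$, we get $\psi(\bar{\mathcal B})\subset\bar{\mathcal A}$. ∎

### 3.4. Parabolic W-algebras of compositions

Let $A_\hbar(\mathfrak p)$ be the Rees algebra of global sections of the universal sheaf of twisted differential operators on $GL_N/P$. It has one parameter $\gamma_j$ for each block of $\mathfrak p$. As in [WWY], we normalize these so that the central character is $\gamma+\hbar\rho_P$.

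Let $M_\pi$ be the unipotent group corresponding to (1.1), and put
$$W_\hbar(\pi,\mathfrak p)=A_\hbar(\mathfrak p)/\!/M_\pi.$$
Its Kazhdan grading has $\deg e_{lk}=1-d_l+d_k$, where $d_l$ is the position of $l$ within its block of $\pi$. Its **Gelfand–Tsetlin subalgebra** is generated by the parameters and the centres of the algebras $U_\hbar(\mathfrak{gl}_{p_1+\dots+p_i})$.

## 4. The quantized Nakajima–Takayama isomorphism

### 4.1. The main theorem

**Theorem 4.1.**

(a) *For a balanced diagram there is an isomorphism of graded $\Bbbk$-algebras $\Phi:\mathcal A\to\mathcal B$ which is the identity on $\Gamma$ and sends $E_i^k$ to $\mathsf E_i^k$. Its classical limit is $\psi^{-1}$.*

(b) *Diagrams related by a transition (1.2) have isomorphic graded algebras $\mathcal B$.*

(c) *For the data of Section 1.2 there is a graded isomorphism*
$$\mathbf Y^\lambda_\mu\otimes\mathbb C[z_{0,1},\dots,z_{0,\ell_0}]\cong W_\hbar(\pi,\mathfrak p)$$
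*identifying the Gelfand–Tsetlin subalgebras. It sends $z_{i,k}+\hbar/2$ to the parameter of the $k$th block of size $n-i$.*

In (a) and (c), the grading on the left is the one from Section 2.1 that matches the degrees of the $E_i^0$. By Lemma 3.1, all three isomorphisms are compatible with specialization of parameters. In particular, (c) gives Theorem C. Combining (c) with Theorem 2.1 also gives the following.

**Corollary 4.2.** *$W_\hbar(\pi,\mathfrak p)$ is free as a left or right module over its Gelfand–Tsetlin subalgebra.*

**Corollary 4.3.** *Suppose that $\ell=\sum\ell_i\geq1$ and that the affine weight $\sum(\ell_i\Lambda_i-v_i\alpha_i)$ is dominant. Then $\mathcal A$ is the quantum Hamiltonian reduction of the differential operators on a space of framed representations of the cyclic quiver with $\ell$ vertices.*

*Proof.* By [NT, §7], transitions lead to a diagram with $v_-=v_+$ at every $\times$. Such a point contributes $D_\hbar(GL_m\times\mathbb C^m)$. Reducing at one of its ends eliminates $GL_m$ and leaves a framing vector. ∎

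### 4.2. Proof of Theorem 4.1(a)

**Step 1: a grading by shifts.** Put $\hat{\mathcal B}=\mathcal B\otimes_\Gamma L$ and
$$\hat{\mathcal B}_\nu=\{x\in\hat{\mathcal B}:\gamma x=x\,\gamma(w-\hbar\nu)\text{ for all }\gamma\in\Gamma\}.$$
Compute $\Gamma$ using the matrices $B_+$ of the points $\times$. The adjoint action of their entries on $D_\Bbbk$ is locally finite.

We use the following theorem [BG, Theorem 2.5]. If $V$ is a finite-dimensional module, then an element of $\Gamma\otimes\Gamma$ kills the bimodule $V\otimes U_\hbar$ whenever it vanishes on $(w+\hbar\nu,w)$ for all weights $\nu$ of $V$. It follows that $\hat{\mathcal B}=\bigoplus_\nu\hat{\mathcal B}_\nu$.

For $f\in L$ and $x\in\hat{\mathcal B}_\nu$, put $fx=xf(w-\hbar\nu)$. This makes $\hat{\mathcal B}$ a $\Lambda$-graded algebra, as in the theory of Galois orders [FO]. The group $\Sigma$ acts on it by automorphisms, with invariants $\mathcal B\otimes_\Gamma K$.

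The same theorem shows that $\mathbf\Delta\in\hat{\mathcal B}_{\mathbf 1}$, and that $\mathsf E_i^0=\sum_r\mathsf E_{i,r}$ with $\mathsf E_{i,r}\in\hat{\mathcal B}_{\varepsilon_{i,r}}$. Since $c_i(w+\hbar\varepsilon_{i,r})-c_i(w)=\hbar w_{i,r}$, we have
$$\mathsf E_i^k=\sum_rw_{i,r}^k\,\mathsf E_{i,r}.\tag{4.1}$$

**Step 2: the $\mathsf E_{i,r}$ satisfy (2.1).** For a polynomial $f(y_1,y_2)$, define $[f]_{ij}$ linearly by
$$[y_1^ky_2^l]_{ij}=\theta_i^k(b\,\mathbf C_ia)\cdot\theta_j^l(b\,\mathbf C_ja).$$
By (4.1), relation (2.1) is obtained by taking the component of degree $\varepsilon_{i,r}+\varepsilon_{j,s}$ in the identities
$$[\zeta_{ij}(y_1-y_2)]_{ij}=[\zeta_{ji}(y_1-y_2)]_{ji}\quad(i\ne j),\qquad[\zeta_{ii}(y_1-y_2)]_{ii}=0.\tag{4.2}$$

At a point $\times$, let $x$ denote the operation $b\mapsto bB_-$ and $y$ the operation $a\mapsto B_+a$. Eliminating $A$ from (3.1) gives
$$(y-x+t)\cdot b_ra_s=(y-x+t-\hbar)\cdot a_sb_r.\tag{4.3}$$
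This remains true after applying any polynomial in $x,y$.

Suppose $i\ne j$. The only noncommuting factors in the product are the $a$ and $b$ of a point $\times$ joining the two arcs. Apply (4.3) at each such point, and use (3.5) to convert $x,y$ into $y_1,y_2$. This proves the first identity in (4.2).

Suppose $i=j$. Let $y_1^ky_2^l$ send $a\otimes a$ to the tensor with entries $(B_+^ka)_p(B_+^la)_q$, and let $\tau$ swap the indices $p,q$. By (3.4), $y_2=\tau y_1\tau+\hbar\tau$, so
$$\tau y_1=y_2\tau-\hbar,\qquad\tau y_2=y_1\tau+\hbar.$$
Therefore $\tau$ commutes with symmetric polynomials in $y_1,y_2$. Moreover, $y_1-y_2+\hbar$ sends symmetric tensors to antisymmetric ones. The same argument shows that symmetric polynomials in the operations $x_1,x_2$ on $b\otimes b$ preserve symmetry.

Define $\langle\,\cdot\,\rangle$ linearly by
$$\langle x_1^{k_1}x_2^{k_2}y_1^{l_1}y_2^{l_2}\rangle=\sum_{p,q}(bB_-^{k_1}\mathbf C_i)_p(bB_-^{k_2}\mathbf C_i)_q(B_+^{l_1}a)_p(B_+^{l_2}a)_q.$$
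A symmetric tensor contracts to zero with an antisymmetric one. So $\langle(y_1-y_2+\hbar)g\rangle=0$ whenever $g$ is symmetric in the $x$'s and in the $y$'s.

If $n\ge2$, then $a$ and $b$ belong to different points and commute. Taking $g=1$ gives (4.2).

If $n=1$, take $g=\prod_{p,q}(y_p-x_q+t)$. By (4.3), moving the second $b$ past the first $a$ replaces the factor $y_1-x_2+t$ by $y_1-x_2+t-\hbar$. After this move, (3.5) lets us set $x_p=y_p$. We obtain $t^2[\zeta_{ii}(y_1-y_2)]_{ii}=0$, and we may cancel $t^2$ by Proposition 3.2.

**Step 3: the generic isomorphism.** Let $R$ be the localization of $\mathcal P$ at the prime $(\hbar)$, and put $\mathcal B_R=\mathcal B\otimes_\Gamma R$. The operator $\sum\theta_i$ preserves $\mathcal B_R$. Its eigenvalue on $\hat{\mathcal B}_\nu$ is congruent to $\sum\nu_{i,r}w_{i,r}$ modulo $\hbar$. These residues are distinct, so $\mathcal B_R$ is a graded subalgebra of $\hat{\mathcal B}$.

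By Proposition 3.3 its reduction modulo $\hbar$ is $\bigoplus\bar Lu^\nu$. By (4.1), $\mathsf E_{i,r}$ reduces to $\bar E_{i,r}$, so the two gradings agree. Each graded piece of $\mathcal B_R$ is a submodule of the free $R$-module $Q\otimes_\Gamma R$ and has one-dimensional reduction. It is therefore free of rank one.

Hence the $\mathsf E_{i,r}$ are invertible, and their ordered Laurent monomials form an $R$-basis of $\mathcal B_R$. By Step 2, the assignment $E_{i,r}\mapsto\mathsf E_{i,r}$ defines an isomorphism $\Phi:\mathcal D\to\hat{\mathcal B}$. It is $\Sigma$-equivariant and respects degrees. It identifies $\bigoplus Ru^\nu$ with $\mathcal B_R$ and reduces to $\psi^{-1}$.

From now on we suppress $\Phi$. Thus $\mathcal A^+\subset\mathcal B\subset\mathcal D^\Sigma=\mathcal B\otimes_\Gamma K$.

**Step 4: $\mathcal A\subset\mathcal B$.** Write $\mathbf\Delta=u^{\mathbf 1}\phi$. By Proposition 3.3, $\phi\in R^\times$ is congruent to $\pm1$ modulo $\hbar$. It is homogeneous, so it has degree $0$. Both $\mathbf\Delta$ and $u^{\mathbf 1}$ commute with all $E_{i,r}$. Hence $\phi$ is invariant under all shifts, and lies in $\operatorname{Frac}\Bbbk$.

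Choose $s$ as in Lemma 2.2(a). Then
$$\mathbf\Delta'u^{\mathbf 1}s=\phi^{-1}s\prod(w_{i,r}-z_{i,k}-\hbar)$$
lies in $\mathcal B\cap K$, which equals $\Gamma$ by Proposition 3.2. No element of $S$ has a nonconstant factor in $\Bbbk$, so $\phi^{-1}\in\Bbbk$. Thus $\phi=\pm1$, and $\mathbf\Delta'=\pm r_{-\mathbf 1}$. This proves that $\mathcal A'\subset\mathcal B$.

Now let $x\in\mathcal A$, and expand it in a $\Gamma$-basis of $Q$, with coefficients in $K$. By Lemma 2.2(b), these coefficients are regular at every height one prime. Hence $x\in Q\cap(\mathcal B\otimes_\Gamma K)=\mathcal B$.

**Step 5: $\mathcal A=\mathcal B$.** Let $\Pi$ be the union of the orbits of the dominant coweights below finitely many given ones. Let $\mathcal A_\Pi\subset\mathcal B_\Pi$ be the submodules of elements supported on $\Pi$. The $\Gamma$-module $\mathcal B_\Pi$ has finite rank and lies in the free module $Q$. So it is finitely generated, and its grading is bounded below.

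Let $x\in\mathcal B_\Pi$. By Proposition 3.3, $\bar x$ lies in $\bar{\mathcal A}$, and it is supported on $\Pi$. By Theorem 2.1(b) it lifts to an element of $\mathcal A_\Pi$. Therefore $\mathcal B_\Pi=\mathcal A_\Pi+\hbar\mathcal B_\Pi$. The graded Nakayama lemma gives $\mathcal B_\Pi=\mathcal A_\Pi$, and every element of $\mathcal B$ lies in some $\mathcal B_\Pi$. ∎

### 4.3. Proof of Theorem 4.1(b)

By Lemma 3.1, it suffices to reduce each side of (1.2) by its unipotent group and by the group of its middle segment. We show that the two results are isomorphic, compatibly with the outer matrices $B_\pm$.

**Reduction to $m'\ge m$.** Reversing a diagram preserves its algebra. At each $\times$ use (3.2). At each $\circ$ use $\tilde C=C^T$, $\tilde z=z+(v_--v_+)\hbar$, and the formulas for $B_\pm$ in (3.2).

If $m'<m$, then $m''\le k$. The reversed right side of (1.2) then has the form of a left side, with dimensions $(m',m'',k)$. Its transition has $\circ$-variable
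$$z-t+(m''-m')\hbar-(\hbar-t)=z+(k-m)\hbar,$$
so it is the reversed left side. We may therefore assume that $p=m'-m\ge0$.

**A common model.** Let $Z$ be the smooth variety of triples $(C',a,\phi)$ of matrices of sizes $m'\times k$, $m'\times1$ and $p\times m'$ such that
$$\operatorname{rk}\phi=p,\qquad\phi C'=0,\qquad\phi a=(1,0,\dots,0)^T.$$
For $p=0$ there are no conditions. The group $N_p$ of upper unitriangular matrices acts on $\phi$ from the left. Let $\mathfrak n_\chi$ be spanned by the elements $-\phi_l\partial_{\phi_j}-\delta_{l,j+1}$ for $j<l$, where $\phi_l$ is the $l$th row. Put
$$\mathcal R=H^0(Z,D_Z/D_Z\mathfrak n_\chi)^{N_p},$$
where $D_Z$ is the sheaf of $\hbar$-differential operators with scalars extended to $\Bbbk$.

Let $\mathsf V_\pm$ denote the vector fields generating the actions of the two outer groups, written with momenta on the right. We claim that both sides are $\mathcal R$, with outer matrices
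$$B_-=\mathsf V_-+z-m\hbar,\qquad B_+=\mathsf V_++z-t+p\hbar.\tag{4.4}$$

**The left side.** Consider the map
$$(C,g)\mapsto(AC,\ a,\ \text{last }p\text{ rows of }g^{-1}).$$
For $p=0$ the last entry is omitted. This map is a principal bundle over $Z$ for the kernel of $GL_m\ltimes U_j\to N_p$, and $\mathfrak u_\chi$ descends to $\mathfrak n_\chi$.

The comoment map of $GL_m$ is its vector field plus the scalar $z+p\hbar$. Conjugation by a formal power of $\Delta$ removes this scalar and adds it to $B_+$. Descent now gives $\mathcal R$. Finally, $DC=\mathsf V_--m\hbar$, which gives (4.4).

**The right side.** Here $m''=k+p+1$, and reduction by $GL_{m''}$ eliminates the invertible matrix of the point $\times$. What remains is the Weyl algebra $\mathcal W$ of $m'\times m''$ matrices with columns $(C',a,g_1,\dots,g_p)$. The same calculation of scalars gives
$$B_-=\mathsf V_-+z-m'\hbar,\qquad B_+=\mathsf V_++z-t.\tag{4.5}$$
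Let $\phi_l$ be the row of momenta dual to $g_l$. We must still reduce by the unipotent group $U'$, whose space $\mathfrak u'_\chi$ is spanned by the entries of
$$f=\big(\phi C',\ \phi a-(1,0,\dots,0)^T\big)\qquad\text{and}\qquad\phi_lg_j-\delta_{l,j+1}\quad(j<l).$$

Apply the Fourier transform in $g_1,\dots,g_p$, so that $(C',a,\phi)$ become the coordinates. The second family of elements becomes $\mathfrak n_\chi$, and $p\hbar$ is added to $B_+$. Put $Q'=\mathcal W/\mathcal W\mathfrak u'_\chi$, and let $\Omega$ be the open set where $\operatorname{rk}\phi=p$.

We claim that $Q'\to H^0(\Omega,Q')$ is bijective. Its kernel and cokernel are $U'$-equivariant $\mathcal W$-modules supported outside $\Omega$. The maximal minors of $\phi$ are $U'$-invariant. So if either module were nonzero, it would contain a nonzero invariant vector $v$ killed by these minors. Then
$$\mathfrak u'_\chi v=0,\qquad(\phi_1\wedge\dots\wedge\phi_p)\,v=0.$$
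Contracting the second equation with $a$ gives $(\phi_2\wedge\dots\wedge\phi_p)v=0$. Since $g_j$ commutes with $\phi_l$ for $l>j$, contracting successively with $g_1,\dots,g_{p-1}$ gives $v=0$. This proves the claim.

On $\Omega$, the map $f$ is a submersion with zero set $Z$. Locally, $D_\Omega/D_\Omega f$ is a free right $D_Z$-module on the monomials in vector fields dual to $f$. The normal subgroup $U_0\subset U'$ with comoment map $f$ acts by translating these vector fields. Hence the $U_0$-invariants of $Q'|_\Omega$ are $D_Z/D_Z\mathfrak n_\chi$, and $(Q')^{U'}=\mathcal R$.

This identification is given by the action on multiples of the delta function $\delta(f)$. That function is invariant under $N_p$ and $GL_{m'}$, and has degree $-p$ in each column of $C'$. So the identification adds $p\hbar$ to $B_-$. Thus (4.5) becomes (4.4).

Both identifications give $C'$, $a$ and $\phi_l$ the degrees $0$, $d$ and $1-d-l$. The isomorphism is therefore graded. ∎

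## 5. Proof of Theorem 4.1(c): finite type

Take the balanced diagram of Section 1.2 and set every $t_i=\hbar/2$. By Theorems 2.1(d) and 4.1(a), its algebra is the left side of (c).

Cut the circle at the start of arc $0$, where the dimension is $0$. Use transitions to move every $\circ$ to the right of every $\times$. Each transition raises by $1$ both the increment $v_+-v_-$ at the $\times$ and the drop $v_--v_+$ at the $\circ$. The drops start at $0$, so all dimensions stay nonnegative.

In the final diagram, the points $\times$ come first and have increments $p_1,\dots,p_n$. They are followed by the points $\circ$, whose drops $k_1\ge k_2\ge\cdots$ are the block sizes of $\mathfrak p$. A point $\circ$ that started on arc $i$ has drop $n-i$ and variable $z_{i,k}-(n-i)\hbar/2$. By Theorem 4.1(b) the algebra has not changed. We compute it in two stages.

**The points $\circ$.** Let $\mathcal T$ be the reduction of the chain of points $\circ$ at all of its segments except the first, which has dimension $N$. The locus where all maps $C$ are surjective is a principal bundle over $GL_N/P$. Restricting to it gives a graded homomorphism $\mathcal T\to A_\hbar(\mathfrak p)$. Under this map, each parameter $\gamma_j$ is the variable of the $j$th point plus a multiple of $\hbar$.

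Because the drops decrease, the theorem of Kraft and Procesi [KP] applies. It says that the classical reduction at parameter zero is the closure of the Richardson orbit of $\mathfrak p$, and that this closure is normal. Its coordinate ring is therefore $\mathbb C[T^*(GL_N/P)]$. So our map is an isomorphism modulo $\hbar$ and the parameters.

Both algebras are nonnegatively graded, and $A_\hbar(\mathfrak p)$ is free over the parameter ring. By the graded Nakayama lemma, $\mathcal T\cong A_\hbar(\mathfrak p)$.

Let $\mathfrak{gl}_N$ act through $B_-+\frac{N+1}2\hbar$, so that its Harish-Chandra coordinates are the $w_r$. By (3.3), a point with variable $z$ and drop $k$ contributes the string $z+\hbar,\dots,z+k\hbar$ to the central character. The corresponding $\gamma_j$ is the midpoint of this string. For a point that started on arc $i$, this midpoint is $z_{i,k}+\hbar/2$.

**The points $\times$.** Consider a point with $m<m'$, followed by an algebra with incoming matrix $B_-$ of size $m'$. Reduction by $GL_{m'}$ eliminates $g$ and identifies $e$ with $B_-$, up to a scalar. What remains is the reduction by $\mathfrak u_\chi$. The new incoming matrix is the upper left $m\times m$ block of $B_-$, again up to a scalar.

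Apply this to the points $\times$ from right to left. The scalars do not affect off-diagonal entries, and the $n$ spaces $\mathfrak u_\chi$ together span (1.1). By Lemma 3.1 the result is
$$A_\hbar(\mathfrak p)/\!/M_\pi=W_\hbar(\pi,\mathfrak p).$$
With $d=0$ at every $\times$, the grading is the Kazhdan grading.

It remains to match the commutative subalgebras. By (3.3) and its reverse, the centres on the two sides of a point $\circ$ generate the same subalgebra over $\Bbbk$. So the subalgebra generated by the centres at all segments is unchanged by transitions. For the balanced diagram it is $\Gamma$, and for the final diagram it is the Gelfand–Tsetlin subalgebra of $W_\hbar(\pi,\mathfrak p)$. ∎
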